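\documentclass[reqno,11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\M}{\mathcal M}\newcommand{\HH}{\mathcal H}\newcommand{\hh}{\mathfrak h}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Dry Ten Martini Problem for Type I operators]{Dry Ten Martini Problem for Type I operators, including the critical case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Ge, Jitomirskaya and You that all gaps of a Type I operator are open, for every irrational frequency. In particular, all gaps of the critical almost Mathieu operator stay open under small analytic perturbations.
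\end{abstract}
\maketitle

\section{Motivations and Main Results}

We study the Schr\"odinger operators
\[
(H_{v,\alpha,x}u)_n=u_{n+1}+u_{n-1}+v(x+n\alpha)u_n
\]
on $\ell^2(\Z)$, where $v$ is real analytic on $\T=\R/\Z$ and $\alpha$ is irrational. Neither the spectrum $\Sigma$ nor the integrated density of states $N$ depends on $x$. On each bounded gap of $\Sigma$ one has $N\equiv k\alpha \bmod 1$ for a unique integer $k\neq0$, the \emph{label} of the gap \cite{JM}. One says that \emph{all gaps are open} if every $k\ne0$ occurs.

For the almost Mathieu operator (AMO), $v=2\lambda\cos2\pi x$, this is the Dry Ten Martini Problem. It was solved by Avila, You and Zhou \cite{AYZ} for $\lambda\ne0,\pm1$, and by Borgnia and Faust \cite{BF} for $\lambda=\pm1$. Other potentials require a hypothesis: $v=2\lambda\cos4\pi x$ gives the AMO with frequency $2\alpha$, so no odd label occurs.

Such a hypothesis was proposed by Ge, Jitomirskaya and You \cite{GJY1}. Let
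\[
A^{(E)}(x)=\begin{pmatrix}E-v(x)&-1\\1&0\end{pmatrix}.
\]
For an analytic $\SL(2,\R)$ cocycle $(\alpha,A)$, let $L(\alpha,A;y)$ be the Lyapunov exponent of $(\alpha,A(\cdot+iy))$. It is convex and piecewise affine in $y$, with slopes in $2\pi\Z$ \cite{Av}. The cocycle is of \emph{Type I} if the slope $2\pi$ occurs within the strip of analyticity, that is, if the first positive slope is $2\pi$. An energy $E$ is of Type I if $(\alpha,A^{(E)})$ is, and an operator is of Type I if all $E\in\Sigma$ are. They conjectured that Type I operators have all gaps open. The conjecture was known at supercritical energies ($L>0$ at $y=0$) and at subcritical ones ($L=0$ near $y=0$). We prove it in full. The new case is that of the remaining, \emph{critical}, energies.

\begin{Theorem}\label{main}
Let $\alpha$ be irrational and $v$ real analytic. Every Type I energy $E\in\Sigma$ with $N(E)\equiv k\alpha\bmod 1$, $k\neq0$, is an endpoint of a gap with label $k$. In particular, a Type I operator has all gaps open.
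\end{Theorem}

\begin{Corollary}\label{stable}
Let $\alpha$ be irrational, $\lambda\ne0$ and $h>\max\{0,-\frac1{2\pi}\ln|\lambda|\}$. There is $\delta>0$ such that all gaps are open for every real analytic $v$ with
\[
\sup_{|\Im x|<h}|v(x)-2\lambda\cos2\pi x|<\delta .
\]
For $\lambda=\pm1$, any $h>0$ is allowed.
\end{Corollary}

The Schr\"odinger structure is not needed. Let $R_\theta$ be the rotation by the angle $2\pi\theta$, and let $\rho_f$ be the fibered rotation number.

\begin{Theorem}\label{cocycle}
Let $\alpha$ be irrational and let $A\in C^\omega(\T,\SL(2,\R))$ be homotopic to a constant. If $(\alpha,A)$ is of Type I and $2\rho_f(\alpha,A)\in\alpha\Z+\Z$, then $\theta\mapsto\rho_f(\alpha,R_\theta A)$ is constant on a one-sided neighborhood of $0$.
\end{Theorem}

The proof also yields an ordering of the gaps of the AMO.

\begin{Theorem}\label{order}
For the AMO with $\alpha$ irrational and $\lambda\ne0$, the maximum of the Lyapunov exponent over the gap with label $k$ depends only on $|k|$ and is strictly decreasing in $|k|$.
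\end{Theorem}

\begin{Remark}
In the example $v=2\lambda\cos4\pi x$ the first positive slope is $4\pi$, so Theorem \ref{main} fails for the next possible slope. Further counterexamples outside the Type I class are reported in \cite{GJY3,LXZ}. We do not obtain an explicit lower bound for the lengths of the gaps.
\end{Remark}

\subsection{Previous progress}

Avila and Jitomirskaya \cite{AJ} proved that the spectrum of the AMO is a Cantor set. Before \cite{AYZ}, all gaps were known to be open under arithmetic conditions on $\alpha$ \cite{CEY,Pu,AJ,AJ2}. At critical coupling, Borgnia and Faust \cite{BF} show that the maximum of the Lyapunov exponent over a gap is monotone in $\lambda$. That quantity was studied earlier by Riedel \cite{Ri}. Their proof rests on an identity specific to the cosine. Another proof for the critical AMO, by Avila, You and Zhou, is mentioned in \cite{GJY3}; we have not seen it.

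For Type I operators, Cantor spectrum was proved in \cite{GJY1,GJY2}. Theorem \ref{main} is due to Li, Xu and Zhou \cite{LXZ} at supercritical energies. At subcritical energies it is due to Ge \cite{Ge} and to Li (see \cite{Ge}). These arguments use almost reducibility of the cocycle or of the center of its Aubry dual, which is not available at critical energies. Our proof does not use these results, and it treats the three regimes together.

\subsection{Novelty, ideas of the proof}

Let $\beta(\alpha)=\limsup q_n^{-1}\ln q_{n+1}$, where $p_n/q_n$ are the convergents of $\alpha$.

The first ingredient is a \emph{straightening theorem} (Section \ref{s:straight}). If $\beta(\alpha)=0$, every Type I cocycle homotopic to a constant is analytically conjugate to a member of an explicit family of trigonometric polynomials of order one. The gluing construction follows Birkhoff's treatment of difference equations \cite{Bi}, and the statement is analogous to the straightening of polynomial-like maps \cite{DH}. Related families appear in Herman's example \cite{He} and in the monodromy matrices of Buslaev and Fedotov \cite{BuF}.

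The second ingredient is \emph{monotonicity in the label} (Section \ref{s:model}). At fixed coupling, the family connects the gap of the AMO with label $k$ to the gap with label $k-1$. As in \cite{Ri,BF}, we follow the maximum of the Lyapunov exponent over a gap. We determine the sign of its derivative from a conjugate function and the argument principle. A single open gap with a large label then forces all gaps with smaller labels to be open, throughout the family.

For $\beta(\alpha)>0$ we straighten at a nearby Diophantine frequency, with a conjugacy of size $e^{o(q)}$. We then use periodic approximation and subexponential estimates for labels of size $o(q)$, following the scheme of \cite[Section 6]{AYZ}.

\section{Preliminaries}

We write $z=e^{2\pi ix}$, $D_d=\diag(e^d,e^{-d})$ and $v\wedge w=\det(v,w)$. We identify $t\in\R/\Z$ with the direction of $(\cos\pi t,\sin\pi t)$, and put
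\[
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]

\subsection{Cocycles, uniform hyperbolicity}

The iterates of $(\alpha,A)$ are $A_n(x)=A(x+(n-1)\alpha)\cdots A(x)$, and $L(\alpha,A)=L(\alpha,A;0)$. A \emph{conjugacy} is a real analytic matrix function $B$ with $\det B=\pm1$ and $B(x+1)=\pm B(x)$. It takes $A$ to $B(\cdot+\alpha)^{-1}AB$. We denote by $\deg B$ the degree of the direction of its first column.

We use the following standard facts on uniformly hyperbolic (UH) cocycles. Being UH is an open condition in $(\alpha,A)$. The unstable and stable directions $u,s$ are continuous in $(\alpha,A)$ and holomorphic in $x$. For a real UH cocycle, the degree of $u$ is called the \emph{winding}. Let $M(x)$ be the matrix equal to $1$ on $u(x)$ and to $-1$ on $s(x)$. Then $L$ is smooth in $A$, and
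\begin{equation}\label{dL}
\dot L=\frac12\int_\T\tr\big(MA^{-1}\dot A\big)\,dx .
\end{equation}
Moreover, $L$ is locally H\"older in $\alpha$ on the UH set. Indeed, $\int\ln\|A_{n+1}\|-\int\ln\|A_n\|$ is $L+O(e^{-cn})$, and it is $e^{Cn}$-Lipschitz in $\alpha$.

\subsection{Global theory}

\begin{Theorem}[\cite{Av,BJ,AJS}]\label{global}
Let $\alpha$ be irrational and $A\in C^\omega(\T,\SL(2,\C))$.
\begin{enumerate}
\item The function $y\mapsto L(\alpha,A;y)$ is convex, with slopes in $2\pi\Z$. It is even if $A$ is real.
\item Suppose it is positive at $y_0$. Then it is affine near $y_0$ if and only if $(\alpha,A(\cdot+iy_0))$ is UH.
\item $L$ is jointly continuous at $(\alpha,A)$ in the analytic topology.
\end{enumerate}
\end{Theorem}

Suppose that $(\alpha',A')\to(\alpha,A)$ uniformly, that $\alpha$ is irrational and that $q\to\infty$. The uniform subadditive ergodic theorem \cite{Fu} and submultiplicativity give
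\begin{equation}\label{upper}
\sup_{x\in\T}\|A'_n(x)\|\le e^{nL(\alpha,A)+o(q)},\qquad 0\le n\le q .
\end{equation}

\subsection{Rotation number, barriers}

Let $A:\T\to\SL(2,\R)$ be homotopic to a constant. Its projective action has a continuous lift $F_x:\R\to\R$, which is $1$-periodic in $x$ and unique up to an integer. For irrational $\alpha$, let $\varrho(F)\in\R$ be its translation number over $x\mapsto x+\alpha$. This is monotone in $F$, and $\varrho\equiv2\rho_f \bmod 1$. For $A^{(E)}$, a continuous family of lifts is nonincreasing in $E$, and $N(E)=1-\varrho$ for a suitable choice of it. Thus the label of a gap is minus the winding. Recall also that $\Sigma$ is the support of $dN$, and is the set of $E$ for which $(\alpha,A^{(E)})$ is not UH.

Now let $\alpha\in\R$, $k\in\Z$ and $0<\Delta\le1$. An \emph{upper barrier} for $F$, of degree $k$ and margin $\Delta$, is a $\Delta^{-1}$-Lipschitz function $g:\R\to\R$ with
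\[
g(x+1)=g(x)+k,\qquad F_x(g(x))\le g(x+\alpha)-\Delta .
\]
A \emph{lower barrier} satisfies $F_x(g(x))\ge g(x+\alpha)+\Delta$ instead. We call $(\alpha,A)$ \emph{$(k,\Delta)$-guarded} if every lift has an upper or a lower barrier of degree $k$ and margin $\Delta$.

\begin{Lemma}\label{barrier}
\begin{enumerate}
\item For fixed $\alpha$, the $(k,\Delta)$-guarded cocycles form a closed set in $C^0$.
\item If $(\alpha,A)$ is $(k,\Delta)$-guarded and $|\alpha'-\alpha|\le\Delta^2/2$, then $(\alpha',A)$ is $(k,\Delta/2)$-guarded.
\item Let $B$ be a conjugacy with $\|B\|_{C^1}\le Q$ which takes $A$ to a $(K,\Delta)$-guarded cocycle. Then $A$ is $(\deg B+K\det B,\ \Delta/(2Q^2))$-guarded.
\item Let $\alpha$ be irrational and $\varrho(F)=k\alpha$. If $F$ has an upper barrier of degree $k$ and margin $\Delta$, then $\varrho(F')=k\alpha$ whenever $F\le F'\le F+\Delta$. For a lower barrier, the same holds whenever $F-\Delta\le F'\le F$.
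\end{enumerate}
\end{Lemma}

\begin{proof}
Part (1) follows from the Arzel\`a--Ascoli theorem, and (2) is immediate. For (3), apply $B$ to the barrier. The projective action of $B$ is $Q^2$-bi-Lipschitz in $t$ and $Q^2$-Lipschitz in $x$. For (4), the $n$-th iterate of $F'$ sends $g(x)$ below $g(x+n\alpha)=nk\alpha+O(1)$. Hence $\varrho(F)\le\varrho(F')\le k\alpha$. The other case is symmetric.
\end{proof}

\begin{Lemma}\label{UHbarrier}
Let $(\alpha,A)$ be real analytic, homotopic to a constant, and UH with winding $K$. Normalize the invariant vectors by $\|u\|=1$ and $u\wedge s=1$. Put $m_n=\|A_nu\|$ and $w=\sum_{n\ge0}m_n^{-2}$. Then the lift which preserves the graph of $u$ has both an upper and a lower barrier of degree $K$. Their margins are at least $cQ^{-C}$, where $c,C$ are absolute constants and $Q$ bounds $\|A\|_{C^0}$ and the $C^1$ norms of $u,s,w$.
\end{Lemma}

\begin{proof}
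On the directions $u+\eta s$, the cocycle acts by $\eta\mapsto\eta/m_1^2$. Since $m_1^2w=m_1^2+w(\cdot+\alpha)$, it sends $\pm1/w$ to $\pm1/(m_1^2+w(\cdot+\alpha))$. The directions $u\pm s/w$ are therefore the required barriers.
\end{proof}

\section{Monotonicity in the Label}\label{s:model}

In this section $\alpha$ may be rational.

\subsection{Loops of order one}

A \emph{loop of order one} is a map $P=C_0+zC_1+z^{-1}\overline{C_1}$ from $\T$ to $\SL(2,\R)$. Necessarily $\det C_1=0$. We call $\lambda=|\tr C_1|$ its \emph{coupling}. The almost Mathieu cocycle $A^{\lambda,E}$, $\lambda>0$, is an example.

\begin{Lemma}\label{height}
Let $P$ be a loop of order one with coupling $\lambda$.
\begin{enumerate}
\item If $\alpha$ is irrational, then $L(\alpha,P;y)-2\pi y\to\ln\lambda\in[-\infty,\infty)$ as $y\to\infty$. If $\lambda>0$, then $L(\alpha,P;y)=\max\{L(\alpha,P),\ln\lambda+2\pi|y|\}$.
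\item If $\alpha=p/q$, then $\tr P_q(x)=a+2\lambda^q\cos(2\pi qx+\phi)$ for constants $a,\phi$.
\end{enumerate}
\end{Lemma}

\begin{proof}
As $y\to\infty$, $zP$ tends to $\overline{C_1}$, which has eigenvalues $0$ and $\tr\overline{C_1}$. The limit in (1) follows from the cone criterion if $\lambda>0$, and from $C_1^2=0$ if $\lambda=0$. Theorem \ref{global}(1) then leaves only the slopes $0$ and $2\pi$ for $y>0$. In (2), the trace is a $1/q$-periodic trigonometric polynomial of order at most $q$, and its top coefficient is $\pm(\tr C_1)^q$.
\end{proof}

For $\lambda>0$ we define the \emph{height} of $(\alpha,P)$ by
\[
\hh=L(\alpha,P)-\max\{0,\ln\lambda\}\quad(\alpha\text{ irrational}),\qquad
\hh=\frac{|a|}{2+2\lambda^q}-1\quad(\alpha=p/q).
\]
By Lemma \ref{height} and Theorem \ref{global}, $\hh$ is continuous in $P$, and it is positive exactly when $(\alpha,P)$ is UH. On UH loops of a given coupling it is a smooth function of $L$ with positive derivative. In the rational case this follows from $qL=\int\operatorname{arcosh}(|\tr P_q|/2)\,dx$.

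\subsection{The model family}

For $d_1,d_2>0$ and $\theta\in\R$, let
\begin{equation}\label{model}
P^{d_1,d_2,\theta}(x)=D_{d_1}R_{\frac{\theta+x}2}D_{d_2}R_{\frac{\theta-x}2}
=D_{d_1}\big(\cosh d_2\,R_\theta+\sinh d_2\,R_x\sigma_3\big).
\end{equation}
This is a loop of order one, homotopic to a constant, with coupling $\lambda=\sinh d_1\sinh d_2$. A continuous family of lifts $F^\theta$ is increasing in $\theta$, and
\begin{equation}\label{period}
P^{d_1,d_2,\theta+1/2}(x+\tfrac12)=-P^{d_1,d_2,\theta}(x),\qquad F^{\theta+1/2}_{x+1/2}=F^\theta_x+1 .
\end{equation}
With $G(x)=\sigma_3D_{d_2}R_{(\theta-x)/2}$ we also have
\begin{equation}\label{swap}
G(x+\alpha)P^{d_1,d_2,\theta}(x)G(x)^{-1}=P^{d_2,d_1,\alpha/2-\theta}(x+\alpha/2).
\end{equation}
This conjugacy changes the winding $K$ into $1-K$.

Put $E=e^{d_1}\cosh d_2\cos2\pi\theta$ and $b=\cosh d_2\sin2\pi\theta$. Then $\hat P=D_{d_1/2}^{-1}P^{d_1,d_2,\theta}D_{d_1/2}$ equals
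\[
\begin{pmatrix}E+e^{d_1}\sinh d_2\cos2\pi x&-b+\sinh d_2\sin2\pi x\\
b+\sinh d_2\sin2\pi x&e^{-2d_1}E-e^{-d_1}\sinh d_2\cos2\pi x\end{pmatrix}.
\]
Let $\M_\lambda$ be the closure of the set of all translates of the loops $\hat P$ with coupling $\lambda$ and $d_1\ge d_2$. The formula shows two things.

\begin{itemize}
\item[(M1)] Let $\lambda$ range over a compact subset of $(0,\infty)$. On $\M_\lambda$, all Fourier coefficients are bounded except $E$, the mean of the top left entry. For large $|E|$, a constant cone shows that the loop is UH with winding $0$ and that $L\ge\ln|E|-C$. So a sequence of such loops has a convergent subsequence if its Lyapunov exponents are bounded, or if its terms are UH with nonzero winding.
\item[(M2)] If $\lambda$ is fixed, $d_1\to\infty$, $\theta\in[0,1/2]$ and $E$ converges to $E_\infty$, then $\hat P\to A^{\lambda,E_\infty}(\cdot+\frac12)$. In particular, $\M_\lambda$ contains all translates of the almost Mathieu cocycles.
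\end{itemize}

Fix $\alpha$ and $\lambda>0$, so that $d_1$ determines $d_2$. Let $h_K(d_1)$ be the supremum of $\hh$ over the $\theta$ for which $(\alpha,P^{d_1,d_2,\theta})$ is UH with winding $K$. For $K\neq0$, let $\eta_K$ be the supremum of $\hh$ over the $E$ for which $(\alpha,A^{\lambda,E})$ is UH with winding $K$. An empty supremum is $0$. The identity $\sigma_3A^{\lambda,E}(x+\frac12)\sigma_3=-A^{\lambda,-E}(x)$ gives $\eta_{-K}=\eta_K$.

\begin{Theorem}\label{chain}
Let $\alpha\in\R$ and $\lambda>0$.
\begin{enumerate}
\item For $K\ge1$ we have $\eta_K\ge\eta_{K+1}$, and the inequality is strict if $\eta_{K+1}>0$.
\item For all $K\in\Z$ and $d_1>0$ we have $h_K(d_1)\ge\eta_{|K|+1}$.
\end{enumerate}
\end{Theorem}

The theorem rests on the following proposition, whose proof we postpone to Section \ref{s:sign}.

\begin{Proposition}\label{sign}
Suppose that $(\alpha,P^{d_1,d_2,\theta})$ is UH with winding $K\ge1$, and that $\partial_\theta L=0$. Then
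\[
\gamma:=\tanh d_1\,\partial_{d_1}L-\tanh d_2\,\partial_{d_2}L<0 .
\]
\end{Proposition}

Along the curve $\sinh d_1\sinh d_2=\lambda$, the derivative of $L$ with respect to $d_1$ is $\gamma\coth d_1$.

\begin{proof}[Proof of Theorem \ref{chain}]
Let $K\ge1$ and $d'<d$, and suppose that $h_K(d)>0$. Consider the set of $(d_1,\theta)\in[d',d]\times\R/\frac12\Z$ at which the model is UH, has winding $K$ and satisfies $\hh\ge h_K(d)$. It is compact and meets $\{d_1=d\}$, because $\hh$ is continuous and the winding is locally constant on $\{\hh>0\}$. At a maximum point of $\hh$ on this set we have $\partial_\theta L=0$. By Proposition \ref{sign}, $\hh$ increases when $d_1$ decreases from such a point. So every maximum point has $d_1=d'$, and $h_K(d')>h_K(d)$. Thus $h_K$ is nonincreasing, and strictly decreasing where it is positive.

Next, $h_K(d_1)\to\eta_K$ as $d_1\to\infty$, for every $K\ne0$. The lower bound follows from (M2) and the openness of the UH set. For the upper bound, take maximizers with $\theta\in[0,1/2]$ and with heights bounded away from $0$. By (M1) and (M2), a subsequence converges to an almost Mathieu cocycle. The limit has positive height, so it is UH with winding $K$.

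Finally, \eqref{swap} gives $h_K(d_1)=h_{1-K}(d_2)$. For $K\ge1$ it follows that $h_{K+1}$ tends to $\eta_{-K}=\eta_K$ as $d_1\to0$, while it tends to $\eta_{K+1}$ as $d_1\to\infty$. This proves (1). For $K\ge1$ we get $h_K\ge\eta_K\ge\eta_{K+1}$, and for $K\le0$ we get $h_K(d_1)=h_{1-K}(d_2)\ge\eta_{|K|+1}$. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{order}]
We may assume $\lambda>0$. The spectrum has infinitely many gaps \cite{AJ}, and their labels are distinct. So $\eta_K>0$ for infinitely many $K$. By Theorem \ref{chain}(1), the sequence $(\eta_K)_{K\geq1}$ is positive and strictly decreasing.
\end{proof}

\subsection{Proof of Proposition \ref{sign}}\label{s:sign}

Write a real traceless matrix as $(\Re f)\sigma_3+(\Im f)\sigma_1+cJ$, with $f\in\C$ and $c\in\R$. Conjugation by $R_t$ fixes $c$ and multiplies $f$ by $e^{4\pi it}$. Conjugation by $D_d$ fixes $\sigma_3$, replaces $c$ by $c\cosh2d-\Im f\sinh2d$, and satisfies
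\begin{equation}\label{boost}
D_d(\sigma_1+\tanh d\,J)D_d^{-1}=\sigma_1-\tanh d\,J .
\end{equation}
Denote the factors in \eqref{model} by
\[
g_1=R_{(\theta-x)/2},\qquad g_2=D_{d_2},\qquad g_3=R_{(\theta+x)/2},\qquad g_4=D_{d_1}.
\]
Put $M_0=M$ and $M_j=g_jM_{j-1}g_j^{-1}$, so that $M_4=M_0(\cdot+\alpha)$. Let $(f_j,c_j)$ be the components of $M_j$. They are $1$-periodic, and
\begin{equation}\label{rot}
f_1=e^{2\pi i\theta}z^{-1}f_0,\quad c_1=c_0,\qquad f_3=e^{2\pi i\theta}zf_2,\quad c_3=c_2 .
\end{equation}

\smallskip\noindent\emph{Step 1: the means.}
Write $\langle\cdot\rangle$ for the mean over $\T$. By \eqref{dL}, replacing $g_j$ by $g_je^{tX}$ changes $L$ at the rate $\frac12\langle\tr M_{j-1}X\rangle$. Hence $\partial_\theta L=-\pi\langle c_0+c_2\rangle$. Since $L$ is invariant under translations in $x$, we also have $\langle c_0\rangle=\langle c_2\rangle$. The hypothesis $\partial_\theta L=0$ thus makes every $\langle c_j\rangle$ vanish. The action of $g_2$ and $g_4$ on $c$ then forces every $\langle\Im f_j\rangle$ to vanish. With $a_i=\partial_{d_i}L$ we obtain
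\[
\langle M_0\rangle=\langle M_3\rangle=\langle M_4\rangle=a_1\sigma_3,\qquad
\langle M_1\rangle=\langle M_2\rangle=a_2\sigma_3 .
\]

\smallskip\noindent\emph{Step 2: the conjugate function.}
Let $\HH z^n=-i\operatorname{sgn}(n)z^n$. This operator preserves real functions, and $f+i\HH f$ extends holomorphically to $|z|<1$. The operators $\HH_\pm f=\HH f\pm i\langle f\rangle$ satisfy
\begin{equation}\label{shift}
\HH_+(zf)=z\HH_-f,\qquad \HH_-(z^{-1}f)=z^{-1}\HH_+f .
\end{equation}
With $\tau_i=\tanh d_i$, define the real matrices
\begin{align*}
\Omega_0&=\HH M_0+a_1(\sigma_1-\tau_1J),&\Omega_1&=\HH M_1-a_2(\sigma_1+\tau_2J),\\
\Omega_2&=\HH M_2-a_2(\sigma_1-\tau_2J),&\Omega_3&=\HH M_3+a_1(\sigma_1+\tau_1J),
\end{align*}
and put $\Omega_4=\Omega_0(\cdot+\alpha)$. By Step 1, the complex components of $\Omega_0,\dots,\Omega_3$ are $\HH_+f_0$, $\HH_-f_1$, $\HH_-f_2$, $\HH_+f_3$. Since $\gamma=a_1\tau_1-a_2\tau_2$, the identities \eqref{boost}, \eqref{rot} and \eqref{shift} give
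\begin{equation}\label{cohom}
\Omega_j=g_j\Omega_{j-1}g_j^{-1}+\gamma J\quad(j=1,3),\qquad
\Omega_j=g_j\Omega_{j-1}g_j^{-1}\quad(j=2,4).
\end{equation}

For a traceless matrix $X$, let $Q_X(v)=v\wedge Xv$. Then $Q_{gXg^{-1}}(gv)=Q_X(v)$ for $g\in\SL(2,\R)$, and $Q_J(v)=\|v\|^2$ for real $v$. Follow a real vector through the successive factors of the cocycle, evaluating $Q_{\Omega_j}$ on it. By \eqref{cohom}, the value changes by $\gamma\|v\|^2$ at each rotation and is unchanged at each diagonal factor. Unstable vectors decay exponentially in the past, and stable vectors decay exponentially in the future. Summing the changes, we find that
\[
r:=Q_{\Omega_0}(u)\quad\text{and}\quad r':=-Q_{\Omega_0}(s)\quad\text{are positive multiples of }\gamma .
\]

\smallskip\noindent\emph{Step 3: the argument principle.}
Suppose that $\gamma\ge0$, so that $r,r'\ge0$. Put $e=(1,-i)^T$ and
\[
\xi=Q_{M_0+i\Omega_0}(e).
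\]
Since $\Omega_0-\HH M_0$ is constant, $\xi$ extends holomorphically to $|z|<1$.

Normalize $u\wedge s=1$ and write $e=v_1u+v_2s$. Then
\[
v_2=u\wedge e=-i(u_1-iu_2),\qquad v_1=e\wedge s=i(s_1-is_2).
\]
Both $u$ and $s$ turn through the angle $\pi K$ over a period, so $v_1v_2$ has winding number $-K$. From $e\wedge\bar e=2i$ we get $\Im\zeta>0$, where $\zeta=v_1/v_2$.

We have $Q_{M_0}(e)=-2v_1v_2$ and $Q_{\Omega_0}(e)=rv_1^2+r''v_1v_2-r'v_2^2$, with $r''$ real. Therefore
\[
\Re\frac{\xi}{v_1v_2}=-2-\Big(r+\frac{r'}{|\zeta|^2}\Big)\Im\zeta\le-2 .
\]
So $\xi$ has no zero on $|z|=1$, and its winding number there is $-K<0$. This is impossible for a function holomorphic in the disk. Hence $\gamma<0$.\qed

\section{Straightening}\label{s:straight}

\begin{Theorem}\label{straight}
Let $\alpha$ be irrational with $\beta(\alpha)=0$, and let $0<\epsilon<y_0$. Let $A:\T\to\SL(2,\R)$ be homotopic to a constant and holomorphic in $S=\{|\Im x|<y_0+\epsilon\}$. Assume that
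\begin{equation}\label{typeI}
L(\alpha,A;y)=\ln\lambda+2\pi y\qquad\text{for }|y-y_0|<\epsilon .
\end{equation}
Then a conjugacy $B$, holomorphic in $S$, takes $A$ to an element of $\M_\lambda$.
\end{Theorem}

We first classify the loops of order one.

\begin{Lemma}\label{normal}
Let $P$ be a loop of order one, homotopic to a constant, with coupling $\lambda>0$. Then an entire conjugacy takes $P$ to an element of $\M_\lambda$.
\end{Lemma}

\begin{proof}
Write $C_1=vw^T$ with $v,w\in\C^2\setminus\{0\}$. Call a vector real if it spans a real direction.

Suppose that $v$ is real. After multiplication on the left by a real matrix, the second row of $P$ is a nonzero constant. Since the determinant is constant, $w$ is proportional to that row, so $w$ is real. By transposition, $v$ and $w$ are both real or both nonreal.

If both are real, a constant conjugacy makes $C_1$ a multiple of $\diag(1,0)$, because $\tr C_1\ne0$. Then $\det P=1$ forces $(C_0)_{22}=0$ and $(C_0)_{12}(C_0)_{21}=-1$. A diagonal conjugacy gives a translate of $A^{\lambda,E}$.

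Suppose that both are nonreal. The coefficient of $z$ in $R_x\sigma_3$ is $\frac12ee^T$, with $e=(1,-i)^T$. Also, $\mathrm{GL}(2,\R)$ acts transitively on nonreal directions. After a translation in $x$ we therefore have $P=G_1(C+tR_x\sigma_3)G_2$, with $t>0$ and real matrices $C,G_1,G_2$ such that $\det G_i=\pm1$. Write $C=t'R_\theta+t''R_{\theta'}\sigma_3$ with $t'\ge0$. Then
\[
\det(C+tR_x\sigma_3)=t'^2-|t''e^{2\pi i\theta'}+tz|^2 .
\]
This is constant, so $t''=0$ and $t'^2-t^2=\det G_1G_2=\pm1$. If $t>t'$, then $P$ is homotopic to $G_1R_x\sigma_3G_2$, which is not homotopic to a constant. Hence $(t',t)=(\cosh d_2,\sinh d_2)$ and $G_2G_1\in\SL(2,\R)$.

Write $G_2G_1=R_{\theta_1}D_{d_1}R_{\theta_2}$ with $d_1\ge0$. The conjugacy $G_2^{-1}R_{\theta_1}$ takes $P$ to a translate of a loop \eqref{model}, with $\sinh d_1\sinh d_2=\lambda$. If $d_1<d_2$, apply \eqref{swap}. Finally, conjugate by $D_{d_1/2}$.
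\end{proof}

\begin{proof}[Proof of Theorem \ref{straight}]
By Theorem \ref{global}(2), the cocycle is UH on every horizontal line in the annulus $\mathcal N=\{|\Im x-y_0|<\epsilon\}$. Holomorphic line bundles over $\mathcal N$ are trivial. So there is a holomorphic $\Psi:\mathcal N\to\SL(2,\C)$, with columns along $u$ and $s$, such that
\begin{equation}\label{frame}
A(x)\Psi(x)=\Psi(x+\alpha)\diag(\mu(x),\mu(x)^{-1}).
\end{equation}
The mean of $\ln|\mu|$ at height $y$ is $L(\alpha,A;y)$. By \eqref{typeI}, $\mu=z^{-1}e^{\varphi}$ with $\varphi$ periodic. Since $\beta(\alpha)=0$, we can solve $\psi(x+\alpha)-\psi(x)=\varphi(x)-\langle\varphi\rangle$ on $\mathcal N$. After multiplying the columns by $e^{\pm\psi}$, we may assume that $\mu$ is a constant multiple of $z^{-1}$.

Write $f^*(x)=\overline{f(\bar x)}$. In the variable $z$, the strip $S$ is an annulus. Glue the trivial bundle of rank two over it to trivial bundles over disks around $0$ and $\infty$, using $\Psi$ and $\Psi^*$. This gives a bundle $V$ of degree $0$ over the Riemann sphere. By the Birkhoff--Grothendieck theorem \cite{Gr}, $V\simeq\mathcal O(j)\oplus\mathcal O(-j)$ for some $j\ge0$.

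For $m\in\frac12\Z$, let $W_m$ be the space of holomorphic $f:S\to\C^2$ with $f(x+1)=(-1)^{2m}f(x)$, such that $z^m\Psi^{-1}f$ and $z^{-m}(\Psi^*)^{-1}f$ extend holomorphically over the disks around $0$ and $\infty$ respectively. Thus $W_m\simeq H^0(V\otimes\mathcal O(2m))$. We need three properties.
\begin{itemize}
\item $W_m$ is invariant under $f\mapsto f^*$, so it has a real basis.
\item By \eqref{frame}, the operator $(Tf)(x)=A(x-\alpha)f(x-\alpha)$ maps $W_m$ into $W_{m+1}$.
\item If $f\in W_m$ and $f'\in W_{m'}$, then $f\wedge f'$ is a trigonometric polynomial of order at most $m+m'$. It vanishes if $m+m'<0$.
\end{itemize}

Suppose that $j=0$. A real basis $f_1,f_2$ of $W_0$ trivializes $V$, so $f_1\wedge f_2$ is a nonzero constant. Normalize it to be $\pm1$ and put $B=(f_1,f_2)$. The entries of $B(\cdot+\alpha)^{-1}AB$ are translates of $\pm f_i\wedge Tf_l$, so they have order at most one.

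Suppose that $j\ge1$. Then $W_{-j/2}$ is spanned by a real $f$ without zeros, and $f\wedge Tf$ has order at most $1-j$. We claim that $f\wedge Tf\not\equiv0$. Otherwise $Af=\nu f(\cdot+\alpha)$, where $\nu$ is periodic, has no zeros in $S$, and is real on $\R$. The mean of $\ln|\nu|$ at height $y$ is then independent of $y$. But this mean is a Lyapunov exponent, so it equals $\pm L(\alpha,A;y)$, which contradicts \eqref{typeI}. Hence $j=1$ and $f\wedge Tf$ is a nonzero constant. Normalize it to be $\pm1$ and put $B=(f,Tf)$. Up to sign, the entries of the conjugated cocycle are $0$, $1$, $1$ and a translate of $f\wedge T^2f$. Again they have order at most one.

In both cases we obtain a loop $P$ of order one, homotopic to a constant, which satisfies \eqref{typeI}. By convexity and Lemma \ref{height}(1), $L(\alpha,P;y)-2\pi y$ is constant for $y\ge y_0$. So $P$ has coupling $\lambda$, and Lemma \ref{normal} completes the proof.
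\end{proof}

When $\beta(\alpha)>0$ we straighten at a nearby frequency, and we need estimates on the conjugacy.

\begin{Proposition}\label{quant}
Let $\beta(\alpha)>0$. Let $A$ be homotopic to a constant and of Type I, and define $\lambda$ by \eqref{typeI}. There are $c>0$ and a sequence of convergents $p/q$ of $\alpha$ with the following property. For each of them, there are $\alpha'$, $\lambda'$, $P\in\M_{\lambda'}$ and a conjugacy $B$ taking $(\alpha',A)$ to $(\alpha',P)$, such that
\[
|\alpha-p/q|,\ |\alpha'-\alpha|,\ |\lambda'-\lambda|\le e^{-cq},\qquad
\|B\|_{C^1}\le e^{o(q)},\qquad \deg B=o(q).
\]
\end{Proposition}

\begin{proof}
Choose $y_0$ and $\epsilon$ such that \eqref{typeI} holds on a neighborhood of $[y_0-\epsilon,y_0+\epsilon]$. Put $L_0=L(\alpha,A;0)$ and $L_1=L(\alpha,A;y_0)$, so that $L_0<L_1$. Fix $0<c_0<\min\{\beta(\alpha),\pi\epsilon/2\}$, and take convergents with $|\alpha-p/q|\le\kappa:=e^{-c_0q}$.

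\smallskip\noindent\emph{Step 1: the frequency.}
Consider the $\alpha'\in[\alpha-\kappa,\alpha+\kappa]$ for which $\|n\alpha'\|_\T<\kappa/(10n^2)$ for some $n\ge1$. They form a set of measure at most $\sum_n4n\cdot2\kappa/(10n^3)<2\kappa$. Choose $\alpha'$ in the interval but outside this set. Then $\beta(\alpha')=0$, and
\begin{equation}\label{divisors}
\sum_{n\ge1}\frac{e^{-\pi\epsilon n/2}}{\|n\alpha'\|_\T}=o(q).
\end{equation}
Indeed, the terms with $n\ge q$ contribute $o(1)$. For $n<q$ we have $\|n\alpha'\|_\T\ge1/(2q)$, and each term with $n$ fixed stays bounded.

Uniform hyperbolicity on the lines $|y-y_0|\le\epsilon$ persists at the frequency $\alpha'$, and so does the slope. Thus $(\alpha',A)$ satisfies \eqref{typeI} with some $\lambda'$. By H\"older continuity in the frequency, $|\lambda'-\lambda|\le e^{-cq}$ for some fixed $c\in(0,c_0)$. Theorem \ref{straight} now provides $B$ and $P\in\M_{\lambda'}$.

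\smallskip\noindent\emph{Step 2: the conjugacy near height $y_0$.}
We have $L(\alpha',P;y)=L(\alpha',A;y)$ in $S$. By (M1), we may assume that $P$ converges to a loop $P_\infty$. By Theorem \ref{global}, $L(\alpha,P_\infty;y)=L(\alpha,A;y)$, and $(\alpha,P_\infty)$ is UH on the lines $|y-y_0|<\epsilon$.

Invariant directions vary continuously. Hence, on $|\Im x-y_0|\le\epsilon/2$, the cocycles $(\alpha',A)$ and $(\alpha',P)$ have frames $\Psi$ and $\tilde\Psi$ as in \eqref{frame} which are bounded uniformly in $q$. Their multipliers are $\mu=z^{-1}e^\varphi$ and $\tilde\mu=z^{-1}e^{\tilde\varphi}$, with $\varphi$ and $\tilde\varphi$ uniformly bounded. Since $B$ matches the invariant directions,
\[
B=\Psi\diag(\omega,\pm\omega^{-1})\tilde\Psi^{-1},\qquad \omega(x+\alpha')/\omega(x)=e^{\varphi(x)-\tilde\varphi(x)} .
\]
Write $\omega=z^me^\chi$, with $m\in\frac12\Z$ and $\chi$ periodic. Replacing $B(x)$ by $B(x)P_n(x-n\alpha')$, $n\in\Z$, translates $P$ and changes $m$ into $m-n$. All our bounds are invariant under translation, so we may assume that $|m|\le1/2$.

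The difference $\chi(\cdot+\alpha')-\chi$ equals $\varphi-\tilde\varphi$ up to a constant. By \eqref{divisors}, there is $t\in\R$, depending on $q$, such that
\[
\ln|\omega|=t+o(q)\qquad\text{on }|\Im x-y_0|\le\epsilon/4 .
\]
Similarly, for $n\le q$, the product of $n$ consecutive values of $\tilde\mu$ at height $y_0$ has modulus $e^{nL_1+o(q)}$.

\smallskip\noindent\emph{Step 3: $t=o(q)$.}
The function $\Phi(y)=\ln\sup_x\|B(x+iy)\|$ is even and convex. It equals $|t|+o(q)$ both at $y_0$ and at $y_0+\epsilon/4$. Hence $\Phi=|t|+o(q)$ on all of $[-y_0,y_0]$.

Put $n=\min\{q,\lfloor|t|/L_1\rfloor\}$. Let $G(x)=B(x)P_n(x)^{-1}$ if $t\ge0$, and $G(x)=B(x)P_n(x-n\alpha')$ if $t<0$. By Step 2,
\[
\|G\|\le e^{|t|-nL_1+o(q)}
\]
at height $y_0$. By reality and the maximum principle, the same bound holds on $\R$. On $\R$ we also have $\|P_n^{\pm1}\|\le e^{nL_0+o(q)}$, by \eqref{upper}. Therefore
\[
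|t|-o(q)\le\Phi(0)\le|t|-n(L_1-L_0)+o(q).
\]
This gives $n=o(q)$, and hence $t=o(q)$.

So $\|B\|\le e^{o(q)}$ on $|\Im x|\le y_0$, and Cauchy's estimate bounds the $C^1$ norm. Finally, $\Theta=(B_{11}+iB_{21})^2$ has winding number $\deg B$ and satisfies $|\Theta|\ge e^{-o(q)}$ on $\R$. The mean of $\ln|\Theta|$ at height $y$ is convex in $y$, is at most $o(q)$, and has slope $-2\pi\deg B$ at $y=0$. Hence $\deg B=o(q)$.
\end{proof}

\section{Periodic Approximation and Barriers for the Models}

Let $\Sigma_{\lambda,p/q}$ be the union over $x$ of the spectra of the AMO with frequency $p/q$. It equals $\{|a(E)|\le2+2\lambda^q\}$, where $a(E)$ is the constant in Lemma \ref{height}(2). The polynomial $a$ has degree $q$, and its roots are real and lie in $[-2-2\lambda,2+2\lambda]$. Let $G^j_{\lambda,p/q}$, $1\le j\le q-1$, be the gap on which $N=j/q$. See \cite{AvMS} for these facts.

\begin{Theorem}[\cite{AYZ,AJ}]\label{periodic}
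Let $\alpha$ be irrational and $\lambda>0$. If $p/q\to\alpha$, $1\le k=o(q)$ and $j\equiv kp\bmod q$, then $|G^j_{\lambda,p/q}|\ge e^{-o(q)}$.
\end{Theorem}

For $\lambda<1$ this is \cite[Theorem 6.2]{AYZ}. The case $\lambda>1$ follows from the duality $\Sigma_{\lambda,p/q}=\lambda\Sigma_{1/\lambda,p/q}$. For $\lambda=1$ we use \cite[Theorem 7.3]{AJ}: if $0<\lambda\le1$ and $p/q\to\alpha$, then every open gap has length at least $e^{-o(q)}\lambda^{q/2}$. The only gap that is not open is the one with $j=q/2$ \cite{vM,CEY}.

\begin{Proposition}\label{guard}
Let $\alpha$ be irrational and $\lambda>0$.
\begin{enumerate}
\item For every $K\in\Z$ there is $\Delta>0$ such that $(\alpha,P)$ is $(K,\Delta)$-guarded for all $P\in\M_\lambda$.
\item Let $p/q\to\alpha$, $K=o(q)$ and $|\lambda'-\lambda|\le e^{-cq}$, with $c>0$ fixed. Then there is $\Delta\ge e^{-o(q)}$ such that $(p/q,P)$ is $(K,\Delta)$-guarded for all $P\in\M_{\lambda'}$.
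\end{enumerate}
\end{Proposition}

\begin{proof}
Put $k=|K|+1$ and $\hh_*=\min\{1,\eta_k\}$. Here $\eta_k$ refers to $(\alpha,\lambda)$ in case (1), and to $(p/q,\lambda')$ in case (2).

\smallskip\noindent\emph{Step 1: the size of $\hh_*$.}
In case (1), $\hh_*>0$ by the proof of Theorem \ref{order}. In case (2), let $j\equiv kp\bmod q$. The endpoints of the bands are $2$-Lipschitz in the coupling, so Theorem \ref{periodic} gives $|G^j_{\lambda',p/q}|\ge e^{-o(q)}$.

On this gap, $(\ln|a|)''\le-q/(4+4\lambda')^2$, and $|a|=2+2\lambda'^q$ at both ends. So $\hh\ge e^{-o(q)}$ at the midpoint. The winding $K'$ on the gap satisfies $K'p/q\equiv-j/q\bmod1$. Thus $K'\equiv-k\bmod q$, and $|K'|\ge k$ because $k<q/2$. Theorem \ref{chain}(1) gives $\eta_k\ge\eta_{|K'|}$, so $\hh_*\ge e^{-o(q)}$.

\smallskip\noindent\emph{Step 2: reduction to a single value of $\theta$.}
By Lemma \ref{barrier}(1), it suffices to treat the loops $\hat P$ with $d_1\ge d_2$, with a margin independent of the parameters. Fix $d_1$ and $d_2$. By Theorem \ref{chain}(2), some $\theta$ gives a UH loop with winding $K$ and $\hh\ge\hh_*$. By \eqref{period}, the loop is not UH for every $\theta$, so $\hh$ falls to $0$ at an end of the corresponding interval. Hence there is $\theta_1$ for which the loop is UH with winding $K$ and $\hh=\hh_*$.

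Suppose that, at $\theta_1$, the lift preserving the graph of $u$ has both barriers with margin $\Delta$. Consider any lift $F^\theta-l$, where $\theta\in\R$ and $l\in\Z$. By \eqref{period}, there is $\theta_2\in\theta_1+\frac12\Z$ such that $F^{\theta_2}-l$ has both barriers with margin $\Delta$. By monotonicity in $\theta$, the upper one is a barrier for $F^\theta-l$ if $\theta\le\theta_2$, and the lower one is a barrier if $\theta\ge\theta_2$. It remains to estimate $\Delta$ at $\theta_1$.

\smallskip\noindent\emph{Step 3: the margin.}
In case (1), the loops with winding $K$ and $\hh=\hh_*$ form a compact subset of $\M_\lambda$, by (M1), and all of them are UH. Each has both barriers by Lemma \ref{UHbarrier}. Barriers persist under small perturbations, so the margin is uniform.

In case (2), take any sequence of such loops $P$, and put $\ell=\max\{0,\ln\lambda\}$. Since $\hh_*\le1$, we have $L(p/q,P)\le\ell+o(1)$. By (M1) we may assume that $P$ converges. Theorem \ref{global}(3) and \eqref{upper} give
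\[
\|P_n\|_{C^0}\le e^{n\ell+o(q)}\quad(0\le n\le q),\qquad\text{and hence}\qquad\|P_q\|_{C^1}\le e^{q\ell+o(q)} .
\]
Let $\nu(x)>1$ be the spectral radius of $P_q(x)$. By Lemma \ref{height}(2),
\[
\nu-\nu^{-1}=\sqrt{(\tr P_q)^2-4}\ge|\tr P_q|-2\ge\hh_*(2+2\lambda'^q)\ge e^{q\ell-o(q)} .
\]
So $M=\pm(P_q-P_q^{-1})/(\nu-\nu^{-1})$ has $C^1$ norm at most $e^{o(q)}$. The same bound then holds for the vectors $u$ and $s$ of Lemma \ref{UHbarrier}.

For $n\le q$ we have $m_n\ge\nu/\|P_{q-n}\|_{C^0}\ge e^{-o(q)}$ and $|(\ln m_n)'|\le e^{o(q)}$. Also $\nu=m_q$ and $1-\nu^{-2}\ge e^{-o(q)}$. Therefore
\[
w=(1-\nu^{-2})^{-1}\sum_{n=0}^{q-1}m_n^{-2}
\]
has $C^1$ norm at most $e^{o(q)}$. Lemma \ref{UHbarrier} gives $\Delta\ge e^{-o(q)}$. The sequence was arbitrary, so this estimate is uniform in the parameters.
\end{proof}

\section{Proof of the Main Results}

\begin{Theorem}\label{final}
Let $\alpha$ be irrational, and let $(\alpha,A)$ be of Type I with $A$ homotopic to a constant. For every $k\in\Z$ there is $\Delta>0$ such that $(\alpha,A)$ is $(k,\Delta)$-guarded.
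\end{Theorem}

\begin{proof}
If $\beta(\alpha)=0$, combine Theorem \ref{straight}, Proposition \ref{guard}(1) and Lemma \ref{barrier}(3).

If $\beta(\alpha)>0$, take $p/q$, $\alpha'$, $B$ and $P$ from Proposition \ref{quant}. Put $K=(k-\deg B)\det B$, so that $K=o(q)$. By Proposition \ref{guard}(2), $(p/q,P)$ is $(K,e^{-o(q)})$-guarded. Since $|\alpha'-p/q|\le2e^{-cq}$, Lemma \ref{barrier}(2) shows that $(\alpha',P)$ is $(K,e^{-o(q)})$-guarded too. By Lemma \ref{barrier}(3), $(\alpha',A)$ is $(k,e^{-o(q)})$-guarded. For one sufficiently large $q$, Lemma \ref{barrier}(2) transfers this to the frequency $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{cocycle}]
Under the hypothesis of Theorem \ref{cocycle}, some lift $F$ has $\varrho(F)=k\alpha$ with $k\in\Z$. By Theorem \ref{final}, $F$ has a barrier of degree $k$. A lift of $R_\theta A$ is $F+2\theta$, so Lemma \ref{barrier}(4) proves Theorem \ref{cocycle}.

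For $A=A^{(E)}$ as in Theorem \ref{main}, the same argument applies with degree $-k$. The lifts depend continuously and monotonically on the energy. So Lemma \ref{barrier}(4) shows that $N$ is constant on a one-sided neighborhood of $E$. The interior of this neighborhood lies in a gap with label $k$.

Finally, $N$ maps $\Sigma$ onto $[0,1]$. Hence every label occurs when the operator is of Type I.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stable}]
We may assume $\lambda>0$. Choose $y_0$ with $\max\{0,-\frac1{2\pi}\ln\lambda\}<y_0<h$. On the spectrum of the AMO the height is zero. By Lemma \ref{height}(1) and Theorem \ref{global}(2), the cocycle at height $y_0$ is then UH, with slope $2\pi$. This property is open in $(E,v)$. By compactness, it holds for all $v$ close to $2\lambda\cos2\pi x$ and all $E$ in a fixed neighborhood of the spectrum of the AMO. For small $\delta$, that neighborhood contains the spectrum of $H_{v,\alpha,x}$. So $H_{v,\alpha,x}$ is of Type I, and Theorem \ref{main} applies.
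\end{proof}

\end{document}
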